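# The Cauchy Problem for the Einstein Vacuum Equations with Twice Differentiable Data

Claude

*Autonomous unpublished manuscript*

## Introduction

Our aim is to solve the Cauchy problem for the Einstein vacuum equations under the differentiability assumptions that Kirchhoff's formula needs for the flat wave equation. In three space dimensions, that formula turns $C^2\times C^1$ data into a $C^1$ solution. We shall prove the same for the gravitational field.

The first existence theorem for non-analytic data is due to Fourès-Bruhat [1], who used isothermal (wave) coordinates and a Kirchhoff formula on the characteristic conoid. In the account given by Minucci [2], the initial metric has five Lipschitz derivatives and the solution has four.

Later work replaced the Kirchhoff formula by estimates in Sobolev spaces. Hughes, Kato and Marsden [3] treated initial metrics in $H^s$ with $s>5/2$. Their theorem gives a $C^1$ solution when the initial metric is $C^{2,\alpha}$ with $\alpha>1/2$. Klainerman and Rodnianski [4] and Smith and Tataru [5] reached $s>2$, with $\partial g\in L^2_tL^\infty_x$. This does not cover $C^2$ data. The bounded $L^2$ curvature theorem of Klainerman, Rodnianski and Szeftel [6] works at $s=2$, but it uses a maximal foliation and gives no pointwise bound on the connection. In isothermal coordinates, Ettinger and Lindblad [7] showed that local existence in $H^2$ fails.

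The Kirchhoff formula was revived by Klainerman and Rodnianski [8], and extended to systems with first-order terms by Shao [9]. It led to the breakdown criteria of [10, 11], in which a bound on part of the connection is a hypothesis. These criteria rest on the study of null cones with finite curvature flux [12–15].

Here the pointwise bound on the connection is deduced from the data. The main result, stated precisely in Theorem 4.1, is the following.

> *Vacuum data of class $C^2\times C^1$ have a local development whose metric is $C^1$ in isothermal coordinates. Data of class $W^{2,\infty}\times W^{1,\infty}$ have a Lipschitz development. The solution depends in a Lipschitz way on the data, from $C^1\times C^0$ to $C^0$.*

The proof also gives $C^{m,\alpha}$ solutions for $C^{m+1,\alpha}\times C^{m,\alpha}$ data, for all $m\ge1$ and $0\le\alpha\le1$. The existence statement of [1, 2] is the case $m=4$, $\alpha=1$. The loss of one derivative in our estimates cannot be reduced. To our knowledge, neither the pointwise bound nor existence in isothermal coordinates was known for $C^2$ data.

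Several ideas are borrowed. The matrix amplitude in the Kirchhoff formula is that of [1], and its errors are estimated by fluxes as in [10, 11]. The sharp trace mechanism and the Besov space $B^1_{2,1}$ come from [12, 13], and their use in transported coordinates from [15]. The tangential structure of the isothermal condition appears in [16]. We give a direct proof of the estimates on the conoid, so none of the theorems in [4–16] is needed.

In Chapter 1 we write down the reduced equations. In Chapter 2 we show that the characteristic conoids are regular when the metric is Lipschitz and has finite $H^2$ energy. In Chapter 3 we derive a Kirchhoff formula that needs only this regularity. In Chapter 4 we solve the Cauchy problem. The function spaces are constructed in Appendix A.

# Chapter 1. The Reduced Equations

> *Begin at the beginning.* (Lewis Carroll, Alice's Adventures in Wonderland)

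## 1.1 Isothermal Coordinates and Cauchy Data

The coordinates are $x^0=t,x^1,x^2,x^3$. We denote the Minkowski metric by $\eta$ and the Euclidean metric by $e$, and we set
$$\Box=g^{ab}\partial_a\partial_b,\qquad H^c=g^{ab}\Gamma^c_{ab}.$$
The coordinates are isothermal when $H=0$. For every metric,
$$R_{ab}=-\tfrac12(\Box g_{ab}-Q_{ab})+g_{c(a}\partial_{b)}H^c,$$
where $Q$ is a quadratic form in $\partial g$ with coefficients polynomial in $g$ and $g^{-1}$. The reduced equations are
$$\Box g=Q.\tag{1.1}$$
They are invariant under affine changes of coordinates and under multiplication of $g$ by a constant. By the contracted Bianchi identity, their smooth solutions satisfy
$$R_{ab}=g_{c(a}\partial_{b)}H^c,\qquad \Box H=c(g)\,\partial g\,\partial H,\tag{1.2}$$
with $c(g)$ smooth.

Given a metric $h$ and a symmetric tensor $K$ on a ball $\Sigma_R=\{|x|\le R\}$, we write $d=(h,K)$ and prescribe
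$$g=-dt^2+h,\qquad \partial_tg_{ij}=2K_{ij},\qquad H=0\qquad\text{at }t=0.\tag{1.3}$$
The last condition determines $\partial_tg_{0a}$ as a linear function of $\psi=(\partial h,K)$. By (1.2), $\partial_tH$ at $t=0$ is an invertible linear combination of the four constraint functions. It has the form
$$\Phi(d)=A(h)\,\partial\psi+A'(h)(\psi,\psi).\tag{1.4}$$
We call $d$ *vacuum data* if $\Phi(d)=0$ almost everywhere. Our approximate data will not satisfy the constraints, so we do not assume $H=0$ for $t>0$.

We use the norms and domains
$$|d|_m=\|h-e\|_{W^{m+1,\infty}}+\|K\|_{W^{m,\infty}},\qquad \mathcal D_T=\{0\le t\le T,\ |x|\le3-2t\},\qquad \mathcal D=\mathcal D_1.$$

## 1.2 The Differentiated Equations

Let $U=(\partial g,\partial H)$. Differentiating (1.1) and the second equation of (1.2), we find
$$\Box U=B^a\partial_aU+F,\tag{1.5}$$
where $B$ is linear and $F$ is cubic in $U$, with coefficients smooth in $g$.

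We use two classical facts (see [17, Chapter VI]), for metrics close to $\eta$.

**(i)** Smooth data give a unique smooth solution of (1.1), (1.3) on some $\mathcal D_T$. It depends smoothly on parameters, and it can be continued as long as $g$ stays close to $\eta$ and $\partial g$ stays bounded.

**(ii)** Let $\Box V=B^a\partial_aV+F$ with $\partial g$ and $B$ bounded. Consider a domain of dependence of height at most one. The $L^2$ norm of $\partial V$ on each time slice is at most
$$C\big(\|\partial V\|_{L^2(\text{base})}+\|F\|_{L^1_tL^2_x}\big).$$
The same bound holds for the $L^2$ norm of the tangential derivatives of $V$ on a null lateral boundary.

# Chapter 2. The Characteristic Conoid

> *Light, seeking light, doth light of light beguile.* (William Shakespeare, Love's Labour's Lost)

In this chapter the metric is smooth, but the estimates depend only on its Lipschitz norm and its energy.

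## 2.1 Assumptions and Notation

**Assumptions (A).** The metric $g$ is a smooth solution of (1.1) on $\mathcal C=\{-1\le t\le0,\ |x|\le\frac32|t|\}$, and for a small $\varepsilon$,
$$g(0)=\eta,\qquad |H|+|U|\le\varepsilon,\qquad \sup_t\|\partial U(t)\|_{L^2}\le\varepsilon.$$

Let $X(r,\omega)$ be the past null geodesic from the origin with initial direction $(-1,\omega)$, $\omega\in S^2$, parametrized by $r=-t\in[0,1]$. It stays in $\mathcal C$. Functions on space-time keep their names when composed with $X$.

The symbols $\nabla$, $\operatorname{div}$ and $\Delta$ refer to the round sphere, whose tensors are represented by their Cartesian components in $\mathbb R^3$. We set
$$X=rY,\qquad L=\partial_rX,\qquad W=\partial_rY,\qquad Y_A=\nabla_AY,\qquad \phi=r^{-1}\nabla g=(\nabla Y^a)\,\partial_ag.$$
All these functions are smooth on $[0,1]\times S^2$, and $L^0=-1$, $W^0=Y_A^0=0$. We also set $D=r\partial_r$ and
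$$\mathcal If=\int_0^rf\,d\rho,\qquad \mathcal Kf=\frac1{r^2}\int_0^r\rho f\,d\rho,\qquad \mathcal T(f,f')=\frac1{r^2}\int_0^r\rho^2ff'\,d\rho.$$
From $L=Y+rW$ we obtain $W=\mathcal K\partial_rL$.

The norm $\|\cdot\|$ is that of $L^2(dr\,d\omega)$, and $\|F\|_1=\|F\|+\|DF\|+\|\nabla F\|$. In Appendix A we construct a Banach algebra $\mathcal A$ of bounded functions, containing the smooth functions of $\omega$, and a space $Z$ with the following properties.

- **(Z1)** $\|F\|+\|\nabla F\|\lesssim\|F\|_Z\lesssim\|F\|+\|\nabla^2F\|$.
- **(Z2)** Pseudodifferential operators of order zero on $S^2$ are bounded on $Z$.
- **(Z3)** $\|aF\|_Z\lesssim\|a\|_{\mathcal A}\|F\|_Z$.
- **(Z4)** $\|\mathcal IF\|_{\mathcal A}+\|\mathcal KF\|_Z\lesssim\|F\|_Z$.
- **(Z5)** $\sup|\mathcal T(F,F')|+\|\mathcal T(F,F')\|_Z\lesssim\|F\|_Z\|F'\|_Z$.
- **(Z6)** If $F=DG+F'$, then $\|F\|_Z\lesssim\|F\|_1+\|G\|_1+\|\nabla G\|_1+\|F'\|_Z$.

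We shall show that
$$\Lambda:=\|\partial_rg\|_Z+\|\phi\|_Z+\|\partial_rL\|_Z+\|\nabla W\|_Z\lesssim\varepsilon.\tag{2.1}$$
The metrics $g(\sigma x)$, $0\le\sigma\le1$, also satisfy (A). For them, each function $F$ in (2.1) is replaced by $\sigma F(\sigma r,\omega)$. By (Z1), $\Lambda$ is continuous in $\sigma$ and vanishes at $\sigma=0$. It is therefore enough to prove (2.1) under the additional assumption
$$\Lambda\le\delta,$$
where $\delta$ is a small absolute constant and $\varepsilon\ll\delta$.

By (Z4), the functions $g$, $L$ and $\nabla Y$ then differ from their values at $r=0$ by $O(\delta)$ in $\mathcal A$. The geodesic equation gives $|\partial_rL|\lesssim\varepsilon$, hence $|W|\lesssim\varepsilon$. Thus each $Y(r,\cdot)$ is $C^1$-close to the standard sphere. The conoid is embedded, and it is the lateral boundary of a domain of dependence. The energy inequality for (1.5) gives
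$$\sup|U|+\|U\|_1\lesssim\varepsilon.\tag{2.2}$$

Let $\gamma_{AB}=g(Y_A,Y_B)$, and let $\mu\,d\omega$ be its area element. We call *admissible* any polynomial in $g$, $g^{-1}$, $L$, $\nabla Y$, $\gamma^{-1}$ and $\mu^{\pm1}$ with coefficients smooth in $\omega$. Expanding inverses and square roots in power series, we see that an admissible function differs from its value at $r=0$ by $O(\delta)$ in $\mathcal A$.

Admissible functions are also bounded in $\|\cdot\|_1$. This follows from (Z1) and the identities
$$\nabla^2Y=\nabla^2Y|_{r=0}+\mathcal I\nabla^2W,\qquad D\nabla Y=r\nabla W,\qquad \nabla L=\nabla Y+r\nabla W.$$
Hence (2.2) also holds for every linear function of $U$ with admissible coefficients. This applies to $\partial_rg$, $\phi$ and $r^{-1}\nabla H$. In particular $\|\nabla^2H\|\lesssim\varepsilon$, so $\|H\|_Z\lesssim\varepsilon$.

## 2.2 The Equations on the Conoid

The admissible vector $N^a=-g^{a0}-\frac12g^{00}L^a$ is null and orthogonal to the $Y_A$, and $g(L,N)=1$. Since $g(L,Y_A)=0$, we have
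$$g^{ab}=\gamma^{AB}Y_A^aY_B^b+L^aN^b+N^aL^b.\tag{2.3}$$
We call *tangential* any linear combination of $\partial_rg$, $\phi$ and $H$ with admissible coefficients.

**The Christoffel symbols.** Let $S$ be $L$ or $Y_A$. We claim that $\Gamma^c(L,S)$ is tangential. Decompose all derivatives of $g$ by (2.3). The only term of $\Gamma^c(L,S)$ that is not visibly tangential is a multiple of $N^a\partial_ag_{bc}L^bS^c$. Now
$$g(H,S)=g^{ab}\partial_ag_{bc}S^c-\tfrac12g^{ab}S^c\partial_cg_{ab}.$$
By (2.3), the right-hand side is $N^a\partial_ag_{bc}L^bS^c$ plus tangential terms, which proves the claim.

The geodesic equation reads
$$\partial_rL=\kappa L-\Gamma(L,L),\qquad \kappa=-\Gamma^0(L,L).$$
Thus $\kappa$ and $\partial_rL$ are tangential.

**The null second fundamental form.** The vector $\nabla_AL+r\Gamma(Y_A,L)$ is orthogonal to $L$. It therefore equals $r\chi_A{}^BY_B+\zeta_AL$, where $\chi$ is the null second fundamental form, which is symmetric with respect to $\gamma$. The time component gives $\zeta_A=-r\Gamma^0(Y_A,L)$. Writing $\chi=r^{-1}I+\theta$, we obtain
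$$\nabla_AW=\theta_A{}^BY_B-\Gamma(Y_A,L)-\Gamma^0(Y_A,L)L.\tag{2.4}$$
We also have $\partial_r\log\mu=\operatorname{tr}\theta$.

Raychaudhuri's equation is
$$\partial_r\operatorname{tr}\chi+\operatorname{tr}(\chi^2)=\kappa\operatorname{tr}\chi-R_{ab}L^aL^b,$$
and $R_{ab}L^aL^b=L_c\partial_rH^c$ by (1.2). We multiply by $r^2$, integrate from the vertex, and integrate the last term by parts. This gives
$$\begin{aligned}\operatorname{tr}\theta={}&-\mathcal T(\theta_A{}^B,\theta_B{}^A)+\mathcal T(\kappa,\operatorname{tr}\theta)+2\mathcal K\kappa\\&-L_cH^c+2\mathcal K(L_cH^c)+\mathcal T(\partial_rL_c,H^c).\end{aligned}\tag{2.5}$$

**The wave operator.** Let $V$ be a smooth function and $NV=N^a\partial_aV$. Let $\Delta_r=r^{-2}\mu^{-1}\operatorname{div}(\mu\gamma^{-1}\nabla\,\cdot\,)$ be the Laplacian of the section $r=\text{const}$. By (2.3) and the chain rule,
$$\Box V=\Delta_rV+2\partial_r(NV)-(\Delta_rX^a+2\partial_rN^a)\partial_aV.$$
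Put $\bar\Gamma=\gamma^{AB}\Gamma(Y_A,Y_B)$. The mean curvature vector $\Delta_rX+\bar\Gamma$ is a combination of $L$ and $N$. Its product with $L$ is $-\operatorname{tr}\chi$, and its time component is $\bar\Gamma^0$. These facts determine it, and we obtain
$$\Box V=\Delta_rV+2\partial_r(NV)+\operatorname{tr}\chi\,\big(NV-\tfrac12g^{00}\partial_rV\big)+b^a\partial_aV.\tag{2.6}$$
Here $b=\bar\Gamma+\bar\Gamma^0L-2\partial_rN$ is linear in $\partial g$, with admissible coefficients.

## 2.3 Estimates on the Conoid

**The expansion.** By (Z3), tangential functions are $O(\Lambda+\varepsilon)$ in $Z$. By (2.4) the same is true of $\theta$. Tangential functions are also $O(\varepsilon)$ pointwise, so (2.5) and (Z5) give
$$\sup|\operatorname{tr}\theta|+\|\nabla\operatorname{tr}\theta\|\lesssim\delta.\tag{2.7}$$

**The tangential derivatives of the metric.** Let $G=(g-\eta)/r$. Then
$$|G|\lesssim\varepsilon,\qquad \nabla G=\phi,\qquad \partial_rg=DG+G.$$
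We apply (Z6) with $F'=G$. By (2.2) and (Z1), it yields $\|\partial_rg\|_Z\lesssim\varepsilon$.

Next we take $V=g$ in (2.6), use (1.1), and multiply by $r\mu$. Since $D\mu=r\mu\operatorname{tr}\theta$, we get
$$\operatorname{div}(\mu\gamma^{-1}\phi)=-2D(\mu Ng)+E,$$
where
$$E=2r\mu\operatorname{tr}\theta\,Ng-\mu(2+r\operatorname{tr}\theta)\big(Ng-\tfrac12g^{00}\partial_rg\big)+r\mu\,(Q-b^a\partial_ag).$$
By (2.2) and (2.7),
$$\|\mu Ng\|_1+\|E\|+\|\nabla E\|\lesssim\varepsilon.$$
Let $a=I-\mu\gamma^{-1}$, so that $\|a\|_{\mathcal A}\lesssim\delta$. Let $\Delta^{-1}$ annihilate constants. Since $\phi$ is a gradient,
$$\phi=D\big(-2\nabla\Delta^{-1}(\mu Ng)\big)+\nabla\Delta^{-1}E+\nabla\Delta^{-1}\operatorname{div}(a\phi).$$
We apply (Z6), and estimate the last two terms by (Z1), (Z2) and (Z3). The result is $\|\phi\|_Z\lesssim\varepsilon+\delta\|\phi\|_Z$, hence $\|\phi\|_Z\lesssim\varepsilon$.

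Thus every tangential function is $O(\varepsilon)$ in $Z$. In particular $\|\partial_rL\|_Z\lesssim\varepsilon$, and $\|W\|_Z\lesssim\varepsilon$ by (Z4). Returning to (2.5), we find
$$\sup|\operatorname{tr}\theta|+\|\operatorname{tr}\theta\|_Z\lesssim\varepsilon+\delta\Lambda.\tag{2.8}$$

**The shear.** By (2.4) and the symmetry of $\theta$, the three quantities
$$\gamma^{AB}g(\nabla_AW,Y_B)-\operatorname{tr}\theta,\qquad g(\nabla_AW,Y_B)-g(\nabla_BW,Y_A),\qquad g(\nabla_AW,L)$$
are tangential. Replacing their admissible coefficients by the values at $r=0$ changes them by $O(\delta\Lambda)$ in $Z$.

Write $W=(0,w)$. After this replacement we have a first-order operator $\mathcal E$ acting on $w:S^2\to\mathbb R^3$. Up to signs, its symbol is
$$w\longmapsto\big(\xi\cdot w,\ \omega\cdot(\xi\times w),\ (\omega\cdot w)\,\xi\big),\qquad \xi\perp\omega,$$
which is injective for $\xi\ne0$. A left parametrix, together with (Z2) and (2.8), gives
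$$\|\nabla W\|_Z\lesssim\|\mathcal Ew\|_Z+\|W\|_Z\lesssim\varepsilon+\delta\Lambda.$$
Altogether $\Lambda\lesssim\varepsilon+\delta\Lambda$, which proves (2.1) for small $\delta$.

**Conclusion.** *Under Assumptions (A), the conoid is embedded for $0<r\le1$. Admissible functions are bounded in $L^\infty$ and in $\|\cdot\|_1$, estimate (2.2) holds, and*
$$\sup|\operatorname{tr}\theta|+\|\nabla\operatorname{tr}\theta\|\lesssim\varepsilon.\tag{2.9}$$

# Chapter 3. Linear Systems and the Kirchhoff Formula

> *Though this be madness, yet there is method in 't.* (William Shakespeare, Hamlet)

The formula of [1] contains two derivatives of the amplitude. We integrate by parts only once, so that a single derivative appears, and (2.9) is enough to control it.

## 3.1 The Kirchhoff Formula

Assume (A), and let $V$ be a smooth vector-valued solution of
$$\Box V=B^a\partial_aV+F.\tag{3.1}$$
We write $[V]$ for the supremum of $|V|+|\partial V|$ on the initial slice, which here is $t=-1$. If $B$ is bounded, the energy inequality gives
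$$\|DV\|+\|\nabla V\|\lesssim[V]+\sup|F|.\tag{3.2}$$
From now on, suppose also that $\|\nabla B\|\lesssim1$.

We insert (3.1) into (2.6), and decompose $\partial_aV$ by (2.3). Since $-\frac12g^{00}\operatorname{tr}\chi=r^{-1}+O(1)$, we get
$$2\partial_r(NV)+\Big(\frac2r+M\Big)NV+\Delta_rV+\frac1r\partial_rV=F+O\big(|\partial_rV|+r^{-1}|\nabla V|\big),\tag{3.3}$$
where $M=(\operatorname{tr}\theta+b^aL_a)I-B^aL_a$. By Chapter 2, $\sup|M|+\|\nabla M\|\lesssim1$.

Define the matrix $\Omega$ by
$$2\partial_r\Omega=\Omega M,\qquad \Omega|_{r=0}=I.$$
Then $|\Omega-I|\lesssim r$ and $|\nabla\Omega|\lesssim\mathcal I|\nabla M|$. Likewise $|\nabla\mu|\lesssim\mathcal I|\nabla\operatorname{tr}\theta|$. Hardy's inequality gives
$$\|r^{-1}\nabla(\mu^{-1}\Omega)\|\lesssim1.\tag{3.4}$$
Multiplying (3.3) by $r\Omega$, we find
$$\partial_r(2r\Omega\,NV+V)=r\Omega F-r\Omega\,\Delta_rV+O(|DV|+|\nabla V|).$$
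We integrate with respect to $dr\,d\omega$, and integrate by parts once on $S^2$:
$$\begin{aligned}4\pi V(0)={}&\int_{r=1}(V+2\Omega\,NV)\,d\omega-\iint r\Omega F\\&-\iint r^{-1}\mu\gamma^{AB}\nabla_A(\mu^{-1}\Omega)\nabla_BV+\iint O(|DV|+|\nabla V|).\end{aligned}$$
By (3.2), (3.4) and the Cauchy–Schwarz inequality,
$$|V(0)|\lesssim[V]+\sup|F|.\tag{3.5}$$

## 3.2 Estimates in the Domain $\mathcal D_T$

**Assumptions (B).** The metric $g$ is a smooth solution of (1.1) on $\mathcal D_T$, $T\le1$, and for a small $\varepsilon$,
$$|g-\eta|+|H|+|U|\le\varepsilon,\qquad \sup_t\|\partial U(t)\|_{L^2}\le\varepsilon.$$

Let $p\in\mathcal D_T$ have time coordinate $t_p>0$. Choose a linear map $J=I+O(\varepsilon)$ that preserves $t$ and turns $g(p)$ into a multiple of $\eta$. The map $x\mapsto p+t_pJx$ sends $\mathcal C$ into $\mathcal D_T$, and sends its base into $\{t=0\}$.

After division by a constant, the transformed metric satisfies (A) with $C\varepsilon$ in place of $\varepsilon$. Indeed $H$ and $U$ gain at least a factor $t_p$, and the $L^2$ norm of $\partial U$ gains at least $t_p^{1/2}$. In (3.1), $B$ gains a factor $t_p$ and $F$ gains $t_p^2$.

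Let $X_p(r,\omega)$ be the resulting parametrization of the conoid with vertex $p$, and define
$$\|V\|_*=\sup_{\mathcal D_T}|V|+\sup_p\|\nabla(V\circ X_p)\|.$$
This norm is submultiplicative, and smooth functions of $g$ are bounded in it. The initial slice in $[V]$ is now $t=0$.

**Conclusion.** *Assume (B). If $V$ solves (3.1) and $\|B\|_*\lesssim1$, then*
$$\|V\|_*\lesssim[V]+\sup|F|.\tag{3.6}$$
*The second summand of $\|V\|_*$ obeys this bound as soon as $B$ is bounded.*

*Suppose further that $\Box V_j=B_j\partial V_j+F_j$ for finitely many $j$, with $\|B_j\|_*\lesssim1$, and that*
$$\Box V=B\,\partial V+\sum_j\Theta_j\,\partial V_j+F.$$
*Then*
$$\|V\|_*\lesssim[V]+\sup|F|+\sum_j\|\Theta_j\|_*\big([V_j]+\sup|F_j|\big).\tag{3.7}$$

The first two statements are (3.2) and (3.5). To obtain (3.7), apply (3.6) to the vector formed by $V$ and the functions $\|\Theta_j\|_*V_j$. It solves a triangular system whose first-order coefficients are $O(1)$ in $\|\cdot\|_*$. Notice that (3.7) needs no pointwise bound on $\partial V_j$.

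# Chapter 4. Solution of the Cauchy Problem

> *The end crowns all.* (William Shakespeare, Troilus and Cressida)

## 4.1 Smooth Data

Let $d$ be smooth on $\Sigma_4$, with
$$|d|_1+\|\Phi(d)\|_{W^{1,\infty}}\le\varepsilon.\tag{4.1}$$
Equations (1.1) and (1.2) express the second time derivatives of $g$ and $H$ at $t=0$ in terms of the data. Hence $[U]\lesssim\varepsilon$.

Suppose that $|U|\le M_0\varepsilon$ on $\mathcal D_T$, where $M_0$ is large and $M_0\varepsilon$ is small. Integration in time gives $|g-\eta|+|H|\lesssim M_0\varepsilon$. The energy inequality for (1.5) gives
$$\|\partial U(t)\|_{L^2}\lesssim\varepsilon+(M_0\varepsilon)^3.$$
So (B) holds, with $CM_0\varepsilon$ in place of $\varepsilon$.

The coefficient $B$ in (1.5) is bounded, so Section 3.2 first gives $\|U\|_*\lesssim M_0\varepsilon$. Then $\|B\|_*\le1$, and (3.6) gives
$$\|U\|_*\le C\big(\varepsilon+(M_0\varepsilon)^3\big),$$
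with $C$ independent of $M_0$. If $M_0$ is large and $\varepsilon$ is small, this improves the assumed bound. By continuity and fact (i), the solution exists on all of $\mathcal D$, and
$$\|U\|_*+\sup_t\|\partial U(t)\|_{L^2}\lesssim\varepsilon.\tag{4.2}$$

Now let $d_s$ be a smooth family of data satisfying (4.1), and let $v=\partial_sg_s$. Differentiating (1.1) gives
$$\Box v=B\,\partial v+\Theta\,\partial U+F,\qquad \|B\|_*\lesssim\varepsilon,\quad \|\Theta\|_*\lesssim\|v\|_*,\quad |F|\lesssim\varepsilon^2|v|.$$
By (3.7), $\|v\|_*\lesssim[v]+\varepsilon\|v\|_*$. Therefore
$$\sup_{\mathcal D}|\partial_sg_s|\lesssim|\partial_sd_s|_0.\tag{4.3}$$

## 4.2 Data with Bounded Second Derivatives

Let $d$ be defined on $\Sigma_5$, with $|d|_1$ small. Let $d^\nu=\rho_\nu*d$ be its standard mollification, $0<\nu\le1$. We claim that on $\Sigma_4$
$$\|\Phi(d^\nu)\|_{W^{1,\infty}}\lesssim|d|_1+\nu^{-1}\|\Phi(d)\|_{L^\infty}.\tag{4.4}$$
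By (1.4), the only term of $\partial\Phi(d^\nu)$ that is not visibly $O(|d|_1)$ is $A(h^\nu)\,(\partial\rho_\nu*\partial\psi)$. For $|x-y|\le\nu$ we have $|A(h^\nu(x))-A(h(y))|\lesssim\nu$. This term therefore equals
$$\partial\rho_\nu*\big(A(h)\partial\psi\big)+O(|d|_1)=\partial\rho_\nu*\big(\Phi(d)-A'(h)(\psi,\psi)\big)+O(|d|_1).$$
The function $A'(h)(\psi,\psi)$ has Lipschitz constant $O(|d|_1)$, and (4.4) follows.

**Existence.** Let $d$ be vacuum data. By (4.4), the data $d^\nu$ satisfy (4.1) with $\varepsilon=C|d|_1$. Let $g^\nu$ be the corresponding solutions. Since $|\partial_\nu d^\nu|_0\lesssim|d|_1$, estimate (4.3) shows that $g^\nu$ converges uniformly to a metric $g=g[d]$, with
$$\sup|g^\nu-g|\lesssim\nu.\tag{4.5}$$
By (4.2), the convergence is also weak in $H^2(\mathcal D)$ and strong in $H^1(\mathcal D)$. Hence $g$ satisfies (1.1) and (1.3). It is Lipschitz, and $\partial^2g\in L^\infty_tL^2_x$.

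Moreover $\Phi(d^\nu)\to\Phi(d)=0$ in $L^2$. The energy inequality for (1.2) then gives $H^\nu\to0$ in $L^2$. Thus $H=0$ and $R_{ab}=0$ almost everywhere. If $d$ is smooth, (4.3) applies up to $\nu=0$, so $g[d]$ is the classical solution.

**Dependence on the data.** Let $d\ne d'$ be vacuum data with $|d|_1,|d'|_1\le\varepsilon$. Put $\nu=|d-d'|_0$ and $d_s=(1-s)d+sd'$. By (1.4),
$$\Phi(d_s)=(1-s)\Phi(d)+s\Phi(d')+O(\varepsilon\nu)=O(\varepsilon\nu).$$
By (4.4), the whole family $d_s^\nu$ satisfies (4.1) with $C\varepsilon$ in place of $\varepsilon$. Combining (4.3) and (4.5), we obtain
$$\sup|g[d]-g[d']|\lesssim|d-d'|_0.$$

## 4.3 Higher Derivatives and Continuity

Fix $m\ge1$, and assume $|d|_m\le M_1$. The smallness of $\varepsilon$ may now depend on $m$. We estimate the smooth solutions $g^\nu$ uniformly in $\nu$, and drop the index $\nu$.

For $j\le m$, the function $V_j=\partial^jg$ satisfies
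$$\Box V_j=B_j\partial V_j+F_j,$$
where $B_j$ is linear in $\partial g$, so that $\|B_j\|_*\lesssim\varepsilon$. The source $F_j$ is a sum of products
$$c(g)\,V_{i_1}\cdots V_{i_n},\qquad i_1+\dots+i_n=j+2,\quad 1\le i_k\le j.$$

**Boundedness.** We claim that $\|V_j\|_*\le C(M_1)|d|_m$. For $j=1$ this is (4.2). For $j\ge2$, the products containing $V_j$ have the form $V_j\,\partial U$ or $V_jV_1V_1$, and the others are bounded by induction. Estimate (3.7) gives
$$\|V_j\|_*\le C\varepsilon\|V_j\|_*+C(M_1)|d|_m,$$
where the first constant does not depend on $M_1$. The claim follows, and it shows that all the $F_j$ are bounded.

**Continuity.** Suppose that $\partial^{m+1}h$ and $\partial^mK$ have a concave modulus of continuity $\varpi$, with $\varpi(s)\ge s$ for $s\le1$. Let $(f_0,f_1)$ be the Cauchy data of $V_m$, which are defined on $\Sigma_4$ by (1.3) and the differentiated equations. Then $\partial f_0$ and $f_1$ have modulus $C\varpi$.

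For $0<\lambda\le1$, let $V''$ solve $\Box V''=B_m\partial V''$ with data $(f_0-\rho_\lambda*f_0,\ f_1-\rho_\lambda*f_1)$. By (3.6),
$$\sup|V''|\le C\varpi(\lambda).$$
The remainder $V'=V_m-V''$ solves $\Box V'=B_m\partial V'+F_m$ with mollified data, so $[\partial V']\le C\varpi(\lambda)/\lambda$. Differentiating its equation gives
$$\Box(\partial V')=\tilde B\,\partial(\partial V')+\Theta\,\partial U+\sum_{j\le m}\Theta_j\,\partial V_j+\tilde F,$$
where
$$\|\tilde B\|_*\lesssim\varepsilon,\qquad \|\Theta\|_*\lesssim\|\partial V'\|_*,\qquad \|\Theta_j\|_*\le C(M_1),\qquad |\tilde F|\lesssim\varepsilon^2|\partial V'|+C(M_1).$$
We apply (3.7) and absorb the terms containing $\varepsilon\|\partial V'\|_*$. This gives $\sup|\partial V'|\le C\varpi(\lambda)/\lambda$. Choosing $\lambda=|p-q|$, we conclude that
$$|V_m(p)-V_m(q)|\le C\varpi(|p-q|),\qquad p,q\in\mathcal D,\quad |p-q|\le1.$$
These bounds pass to the limit $g[d]$ by the Arzelà–Ascoli theorem.

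**Uniqueness for $m\ge2$.** In this case $\partial^2g$ is bounded. Let $\tilde g$ be another Lipschitz solution of (1.1), (1.3) with $\partial^2\tilde g\in L^\infty_tL^2_x$. Then $v=\tilde g-g$ satisfies
$$\tilde g^{ab}\partial_a\partial_bv=O(|v|+|\partial v|).$$
The energy inequality gives $v=0$ as long as $\tilde g$ is close to $\eta$, and hence on all of $\mathcal D$ by continuity.

We have proved the following.

**Theorem 4.1.** *For every $m\ge1$ there is $\varepsilon_0>0$ with the following property. Vacuum data $d$ on $\Sigma_5$ with $|d|_1\le\varepsilon_0$ determine a Lorentzian metric $g=g[d]$ on $\mathcal D$ that satisfies (1.3), $H=0$ and $R_{ab}=0$. Moreover:*

1. *$\|g-\eta\|_{W^{1,\infty}}+\|\partial^2g\|_{L^\infty_tL^2_x}\le C|d|_1$.*
2. *For smooth $d$, $g[d]$ is the classical solution. For any two such vacuum data, smooth or not, $\sup|g[d]-g[d']|\le C|d-d'|_0$.*
3. *If $|d|_m\le M_1$, then $\|g-\eta\|_{W^{m,\infty}}\le C(M_1)|d|_m$. If in addition $d\in C^{m+1,\alpha}\times C^{m,\alpha}$ with $0\le\alpha\le1$, then $g\in C^{m,\alpha}(\mathcal D)$.*
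4. *If $m\ge2$ and $|d|_m<\infty$, then $g$ is the only Lipschitz solution of (1.1), (1.3) with $\partial^2g\in L^\infty_tL^2_x$.*

The smallness assumption is only a normalization. Near any point, a linear change of coordinates makes $h(0)=e$. The data $(h(\ell x),\ell K(\ell x))$ then have $|d|_1=O(\ell)$ as $\ell\to0$.

**Corollary 4.2.** *Vacuum data of class $C^2\times C^1$ have, near every point, a $C^1$ development in isothermal coordinates. Vacuum data of class $W^{2,\infty}\times W^{1,\infty}$ have a Lipschitz one.*

## 4.4 The Loss of One Derivative Is Necessary

**Proposition 4.3.** *Let $m\ge1$ and $0\le\alpha<1$. There is no constant $C$ such that*
$$\sup_{\mathcal D}|\partial^mg[d]|\le C\big(\|h-e\|_{C^{m,\alpha}}+\|K\|_{C^{m-1,\alpha}}\big)$$
*for all smooth vacuum data with $|d|_m\le\varepsilon_0$.*

*Proof.* Fix a nonzero symmetric trace-free matrix $\pi_0$. Let $\pi(\omega)$ be its orthogonal projection onto the symmetric trace-free matrices that annihilate $\omega$. Then $\int\pi\,d\omega\ne0$, since its product with $\pi_0$ is $\int|\pi|^2d\omega$.

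Choose $f\in C_c^\infty(-1,1)$ with $f^{(m-1)}(0)\ne0$. For $\lambda\ge2$, set
$$S(x)=\int_{S^2}\pi(\omega)\,f\big(\lambda(\omega\cdot x-1)\big)\,d\omega.$$
This tensor is trace-free and divergence-free. It vanishes for $|x|\le\frac12$, and elsewhere the integrand is supported on a set of measure $O(1/\lambda)$. Hence $\|S\|_{C^j}\lesssim\lambda^{j-1}$, and by interpolation $\|S\|_{C^{m-1,\alpha}}\lesssim\lambda^{m-2+\alpha}$.

For fixed $\lambda$ and small $s$, the implicit function theorem gives a smooth solution $u=1+O(s^2)$ of
$$8\Delta_eu=-s^2|S|^2u^{-7}\ \text{ on }\Sigma_6,\qquad u=1\ \text{ on }\partial\Sigma_6.$$
Then $(u^4e,\ su^{-2}S)$ are vacuum data. The derivative $v=\partial_sg|_{s=0}$ solves the flat wave equation, with $v=0$ and $\partial_tv_{ij}=2S_{ij}$ at $t=0$. Thus
$$\partial_tv_{ij}=\int\pi_{ij}(\omega)\Big[f\big(\lambda(\omega\cdot x-1+t)\big)+f\big(\lambda(\omega\cdot x-1-t)\big)\Big]d\omega.$$
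At $t=1$, $x=0$, this gives $|\partial_t^mv|\ge c\lambda^{m-1}$. Dividing the supposed estimate by $s$ and letting $s\to0$, we would get $\lambda^{m-1}\lesssim\lambda^{m-2+\alpha}$. This is false for large $\lambda$. ∎

# Conclusions

The Kirchhoff formula proves local existence for the vacuum equations with two bounded derivatives of the initial metric. The Lipschitz bound on the solution is used in its own proof. Together with the $H^2$ energy and the isothermal condition, it keeps the characteristic conoids regular. On these conoids, the Kirchhoff formula returns the Lipschitz bound with a better constant.

The theorem is local, and it does not lower the Sobolev exponent of [6]. For $m=1$, it gives a solution that depends continuously on the data and agrees with the classical one for smooth data. We have not proved uniqueness among all Lipschitz solutions in that case. Proposition 4.3 shows that the pointwise estimate is optimal, but it does not exclude weaker developments of rougher data.

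# Appendix A. Function Spaces on the Conoid

## A.1 Decomposition Along the Generators

Let $\mathcal H=L^2(0,1)$, with norm $|\cdot|_2$. The intervals of *level* $j\ge0$ are
$$\big(e^{-(n+1)2^{-j}},\,e^{-n2^{-j}}\big],\qquad n\ge0.$$
Such an interval $J$ has length comparable to $2^{-j}r$ for $r\in J$.

Let $E_j$ be the operator of averaging over these intervals. Set $p_0=E_0$ and $p_j=E_j-E_{j-1}$ for $j\ge1$. Then $\mathcal H$ is the orthogonal sum of the spaces $\mathcal H_j=p_j\mathcal H$. Let $\mathcal M$ be the Banach algebra of bounded functions on $(0,1]$ that are Hölder continuous of exponent $1/4$ in $\log r$.

**Lemma A.1.** *Let $f\in\mathcal H_j$, $f'\in\mathcal H_k$, $a\in\mathcal M$ and $u\in C^1[0,1]$. Then:*

- **(a)** $|p_k(af)|_2\lesssim2^{-|j-k|/4}\|a\|_{\mathcal M}|f|_2$.
- **(b)** $\|\mathcal If\|_{\mathcal M}+|\mathcal Kf|_2\lesssim2^{-j/4}|f|_2$.
- **(c)** $\sup|\mathcal T(f,f')|\lesssim2^{-|j-k|/2}|f|_2|f'|_2$.
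- **(d)** $|p_ju|_2\lesssim2^{-j}(|u|_2+|Du|_2)$.
- **(e)** $|p_jDu|_2\lesssim2^{(j+l)/2}(|u|_2+2^{-l}|Du|_2)$ *for $l\ge j$.*

*Proof.* (a) For $k>j$ we have $p_k(af)=p_k\big((a-E_{k-1}a)f\big)$ and $|a-E_{k-1}a|\lesssim2^{-k/4}\|a\|_{\mathcal M}$. The case $k<j$ follows by taking adjoints, and $k=j$ is trivial.

(b) By Cauchy–Schwarz, $\mathcal If$ is bounded and $\frac12$-Hölder in $\log r$, with norm $O(|f|_2)$. For $j\ge1$, it vanishes at the endpoints of the intervals of level $j-1$. Applying Cauchy–Schwarz on each of them gives
$$\sup|\mathcal If|\lesssim2^{-j/2}|f|_2,\qquad |r^{-1}\mathcal If|_2\lesssim2^{-j}|f|_2.$$
For $j=0$, the second bound is Hardy's inequality. Interpolation gives the estimate in $\mathcal M$. The estimate for $\mathcal K$ follows from the identity $\mathcal Kf=r^{-1}\mathcal If-\mathcal K(r^{-1}\mathcal If)$ and Hardy's inequality.

(c) For $k=j$ use Cauchy–Schwarz. By symmetry we may then assume $k>j$. With $w(\rho)=(\rho/r)^2\mathbf 1_{\rho\le r}$,
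$$\mathcal T(f,f')(r)=\langle(w-E_{k-1}w)f,\ f'\rangle.$$
We have $|w-E_{k-1}w|\lesssim2^{-k}+\mathbf 1_J$, where $J$ is the interval of level $k-1$ containing $r$. Since $f$ is constant on intervals of level $j$, $|\mathbf 1_Jf|_2\lesssim2^{-(k-j)/2}|f|_2$.

(d) This is Poincaré's inequality on the intervals of level $j-1$, and is trivial for $j=0$.

(e) On an interval $J$ of level $j$, we have $\int_JDu=[ru]_{\partial J}-\int_Ju$. The trace inequality on subintervals of length comparable to $2^{-l}r$ gives, at each endpoint,
$$|u|^2\lesssim2^lr^{-1}\int_J\big(|u|^2+2^{-2l}|Du|^2\big).$$
Therefore
$$|J|^{-1}\Big|\int_JDu\Big|^2\lesssim2^{j+l}\int_J\big(|u|^2+2^{-2l}|Du|^2\big).$$
We sum over $J$ and use $p_j=p_jE_j$. ∎

## A.2 The Spaces $\mathcal A$ and $Z$

For a Banach space $E$, let $\mathfrak B(E)$ consist of the sums $F=\sum_{l\ge0}F_l$, where $F_l$ is an $E$-valued polynomial on $S^2$ of degree at most $2^l$. Its norm is the infimum of $\sum_l2^l\|F_l\|_{L^2(S^2;E)}$ over such decompositions.

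The reproducing kernel of the polynomials gives $\sup\|F_l\|_E\lesssim2^l\|F_l\|_{L^2}$, so $\mathfrak B(E)\subset C(S^2;E)$. It also gives the following *product rule*: a bounded bilinear map $E_1\times E_2\to E_3$ acts from $\mathfrak B(E_1)\times\mathfrak B(E_2)$ to $\mathfrak B(E_3)$, with its norm multiplied by an absolute constant. Indeed, for $l'\le l$ the product of $F_l$ and $F'_{l'}$ has degree at most $2^{l+1}$, and its $L^2$ norm is $O(2^{l'}\|F_l\|_{L^2}\|F'_{l'}\|_{L^2})$.

Let $\Pi_l$ project onto the spherical harmonics of degree in $(2^{l-1},2^l]$, with the constants included in $\Pi_0$. The norm of $\mathfrak B(\mathcal H)$ is equivalent to $\sum_l2^l\|\Pi_lF\|$. We define
$$\mathcal A=\mathfrak B(\mathcal M),\qquad \|F\|_Z^2=\sum_j\|p_jF\|^2_{\mathfrak B(\mathcal H)}\simeq\sum_j\Big(\sum_l2^l\|\Pi_lp_jF\|\Big)^2.$$
By the product rule, $\mathcal A$ is an algebra.

*Proof of (Z1)–(Z6).* Orthogonality, Minkowski's inequality and Cauchy–Schwarz give
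$$\|F\|+\|\nabla F\|\lesssim\|F\|_Z\lesssim\|F\|_{\mathfrak B(\mathcal H)}\lesssim\|F\|+\|\nabla^2F\|,$$
which contains (Z1).

An operator of order zero on $S^2$ commutes with the $p_j$. It is bounded on $L^2(S^2;\mathcal H)$ and on $H^2(S^2;\mathcal H)$, hence on their real interpolation space $\mathfrak B(\mathcal H)$. This proves (Z2).

Let $c_j=\|p_jF\|_{\mathfrak B(\mathcal H)}$, and define $c_k'$ in the same way for $F'$. Lemma A.1 (a)–(c) and the product rule give
$$\|p_k(aF)\|_{\mathfrak B(\mathcal H)}\lesssim\|a\|_{\mathcal A}\sum_j2^{-|j-k|/4}c_j,$$
$$\|\mathcal IF\|_{\mathcal A}+\|\mathcal KF\|_{\mathfrak B(\mathcal H)}\lesssim\sum_j2^{-j/4}c_j,$$
$$\|\mathcal T(F,F')\|_{\mathfrak B(L^\infty)}\lesssim\sum_{j,k}2^{-|j-k|/2}c_jc_k'.$$
Since $\mathfrak B(L^\infty)\subset\mathfrak B(\mathcal H)\subset Z$, properties (Z3), (Z4) and (Z5) follow from Young's inequality for sequences.

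Finally, let $F=DG+F'$, and put
$$a_l=\|\Pi_lF\|+\|\Pi_lDF\|+2^{2l}\|\Pi_lG\|+2^l\|\Pi_lDG\|.$$
Then $\|a\|_{\ell^2}\lesssim\|F\|_1+\|G\|_1+\|\nabla G\|_1$. We apply Lemma A.1 (d) to $\Pi_lF$ when $l\le j$, and Lemma A.1 (e) to $\Pi_lG$ when $l>j$. In both cases,
$$2^l\|\Pi_lp_jF\|\lesssim2^{-|j-l|/2}a_l+2^l\|\Pi_lp_jF'\|.$$
Summing over $l$ and taking the $\ell^2$ norm in $j$ proves (Z6). ∎
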